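\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\defn}[1]{\textbf{#1}}
\newcommand{\avg}[1]{\big\langle #1\big\rangle}
\DeclareMathOperator{\id}{id}
\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
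\begin{document}

\title{Levi decomposition and linearization of singular foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Levi decomposition theorem for smooth, real analytic and holomorphic singular foliations. Every semisimple subalgebra of the isotropy Lie algebra at a fixed point, assumed compact in the smooth case, lifts to a Lie algebra of vector fields of the foliation, and these vector fields are linear in suitable coordinates. In particular, the analogue of Conn's linearization theorem holds for singular foliations. No Lie algebroid or geometric resolution is assumed to exist. The results follow from a lifting theorem for compact groups acting up to inner automorphisms, which we prove by averaging logarithms. The same theorem shows that every formal action of a reductive group on a complex analytic singularity can be approximated by convergent actions, without any algebraicity assumption on the singularity.
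\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

A singular foliation is a locally finitely generated module of vector fields which is closed under the Lie bracket \cite{AS}. At a point where all its vector fields vanish, it has a finite-dimensional isotropy Lie algebra, which acts linearly on the tangent space. One would like to know how much of this linear action is present in the foliation itself. For the semisimple part, the answer at the level of formal power series goes back to Cerveau \cite{Cerveau}: it lifts to the foliation, and it acts linearly in suitable formal coordinates. Laurent-Gengoux and Ryvkin extended this to formal neighbourhoods of leaves \cite{LR}, which were then classified by Fischer and Laurent-Gengoux \cite{FL}.

For Poisson structures and Lie algebroids, the corresponding formal statements have analytic and smooth versions. These are the linearization theorems of Conn \cite{Conn84,Conn85} and the Levi decompositions of Zung \cite{Zung03} and of Monnier and Zung \cite{MZ}. Their proofs use the Jacobi identity for a bracket on a free module, so they apply to a singular foliation only after it has been presented as the image of a Lie algebroid. Such presentations have been constructed for particular families, most recently in \cite{DHKQ}, but a minimal system of generators need not carry one \cite{LLS}. Whether Conn's theorem holds for singular foliations is among the open questions collected in \cite[Chapter 3]{LLR}. Zambon has shown that linearizability is a Morita invariant \cite{Zambon}. To our knowledge, no analytic or smooth Levi decomposition has been available for general singular foliations.

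In this paper, we prove both results. They come from a single statement about compact groups, which we formulate first.

Let $\Oc$ be the ring of germs of smooth, real analytic or holomorphic functions at the origin of $\R^n$ or $\C^n$, and let $\m$ be its maximal ideal. Throughout, $\F$ is a finitely generated $\Oc$-module of germs of vector fields which vanish at the origin, and $[\F,\F]\subset\F$. Its \emph{isotropy Lie algebra} is $\g=\F/\m\F$. Fix generators $X_1,\dots,X_q$ of $\F$. For a small constant vector $v$, let $\exp_x(v)$ be the image of $x$ under the time-one flow of $\sum v^iX_i$. A map of the form $x\mapsto\exp_x(v(x))$ with $v(0)=0$ is tangent to the identity, and we call $v$ a \emph{logarithm} of it. An \emph{action of a compact Lie group $K$ modulo $\m\F$} consists of an open cover $(O_i)$ of $K$ and of smooth families $\Phi_i(g,\cdot)$, $g\in O_i$, of automorphisms of $\F$ which satisfy the group law up to maps admitting a logarithm (Definition \ref{def:mod}).

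\begin{introtheorem}\label{thm:lift}
Let $\F$ be smooth or holomorphic, and let $(\Phi_i)$ be an action of a compact Lie group $K$ modulo $\m\F$. There is a smooth action $\rho$ of $K$ on a neighbourhood of the origin, by biholomorphisms in the holomorphic case, with the following property. Every $g_0\in K$ lies in some $O_i$ such that, for $g$ near $g_0$,
\[
\rho_g(x)=\exp_{\Phi_i(g,x)}\big(v(g,x)\big),\qquad v(g,0)=0,
\]
where $v$ is smooth, and holomorphic in $x$ in the holomorphic case. The action $\rho$ is linear after a change of coordinates tangent to the identity.
\end{introtheorem}

A compact semisimple subalgebra of $\g$ gives an action of the corresponding simply connected group modulo $\m\F$. In the analytic categories, we can reach any semisimple subalgebra through a compact real form of its complexification. This leads to the Levi decomposition.

\begin{introtheorem}\label{thm:levi}
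Let $\F$ be smooth, real analytic or holomorphic, and let $\s\subset\g$ be a semisimple subalgebra, of compact type if $\F$ is smooth. The projection $\F\to\g$ has a linear section $Z$ such that
\[
[Z(a),Z(b)]=Z([a,b])\qquad\text{for all }a\in\s,\ b\in\g.
\]
After a change of coordinates tangent to the identity, in the same category as $\F$, the vector fields $Z(a)$ with $a\in\s$ are linear.
\end{introtheorem}

The image of $Z$ generates $\F$, so this is the counterpart of the normal forms of \cite{Zung03,MZ}. In the smooth case, we do not require $\F$ to be closed in the $C^\infty$ topology, nor the relations among its generators to be finitely generated. No condition is placed on the rest of $\g$, and the nearby leaves need not be compact. The case $\s=\g$ is Conn's theorem for singular foliations.

\begin{introtheorem}\label{thm:conn}
Suppose that $\g$ is semisimple, and of compact type if $\F$ is smooth. Then $\F$ is isomorphic near the origin to the foliation of the linear action of $\g$ on the tangent space.
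\end{introtheorem}

The compactness assumption cannot be dropped in the smooth case (Example \ref{ex:GS}).

Theorem \ref{thm:lift} also applies to groups which are neither connected nor semisimple, and this has a consequence in singularity theory. Hauser and M\"uller proved that algebraic singularities have maximal reductive automorphism groups \cite{HM}. Algebraicity enters in the passage from formal to convergent actions. Granger and Schulze met the same difficulty for logarithmic vector fields, and proved convergence for quasihomogeneous hypersurfaces \cite{GS09}. We carry out this passage for all analytic germs. An action of a linear algebraic group on a complete local $\C$-algebra is \emph{rational} if it is algebraic modulo every power of the maximal ideal.

\begin{introtheorem}\label{thm:red}
Let $I\subset\m^2$ be an ideal of $\Oc=\C\{x_1,\dots,x_n\}$, and let a complex reductive group $G$, not necessarily connected, act rationally by automorphisms on the completion of $\Oc/I$. For every $N\ge2$, there is an action of $G$ on $\Oc$ which is linear in suitable holomorphic coordinates, preserves $I$, and induces the given action on $\Oc/(I+\m^N)$.
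\end{introtheorem}

The condition $I\subset\m^2$ only says that the germ is minimally embedded. For $G=\C^*$, the theorem says that an analytic germ which is formally weighted homogeneous, for integer weights of arbitrary signs, is weighted homogeneous in holomorphic coordinates.

Our use of logarithms resembles an idea of Ait Mohamed and Mayrand \cite[Theorem 1 and \S2.2]{AM}. They study changes of tubular neighbourhood through their logarithms, because the condition of being induced by the geometry is nonlinear for an isomorphism and linear for its logarithm. The counterparts here are changes of tubular neighbourhood of a point, and the condition of being inner for $\F$. The formal logarithm of \cite{AM} is used as it stands in \S\ref{sec:red}. It diverges in general and does not see flat maps, so for the main argument we use the pointwise logarithm above, which is read in the path-holonomy charts of Androulidakis and Skandalis \cite{AS}.

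Logarithms can then be averaged over $K$, in the manner of Grove, Karcher and Ruh \cite{GKR} and of Zung \cite{Zung06}. The difficulty is that they are not unique, so that the logarithm of the defect in the group law is not an approximate cocycle. This reflects the failure of the Jacobi identity on generators. However, the error is a logarithm of the identity map, and these form a vector space at each point. The error can therefore be averaged as well, and then removed exactly. The resulting iteration only involves compositions and averages, so it needs no smoothing operators and no division estimates.

\subsection*{Organization of the paper}
The calculus of pointwise logarithms is set up in \S\ref{sec:log}. The averaging procedure and the proof of Theorem \ref{thm:lift} occupy \S\ref{sec:avg}. Theorems \ref{thm:levi} and \ref{thm:conn} are deduced in \S\ref{sec:levi}, and Theorem \ref{thm:red} in \S\ref{sec:red}.

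\section{Logarithms along a singular foliation}\label{sec:log}

In this section, we construct the operations which compose and compare logarithms, and we define actions modulo $\m\F$. Here and in \S\ref{sec:avg}, the foliation is either smooth, with $\K=\R$, or holomorphic, with $\K=\C$. A \defn{family} parametrized by a manifold $P$ is a smooth map defined near $P\times\{0\}$ in $P\times\K^n$, which is holomorphic in $x\in\K^n$ if $\K=\C$.

\subsection{Flows and their coefficients}

For a function $\sigma$ with values in $\K^q$, we write $X_\sigma=\sum_i\sigma^iX_i$. Since $\F$ is involutive, we can choose a skew-symmetric bilinear map $c$, depending on $x$, with $[X_v,X_w]=X_{c(v,w)}$ for all constant $v,w\in\K^q$. All our vector fields vanish at the origin, so their flows exist near the origin for any bounded time.

\begin{lemma}\label{lem:flow}
Let $\sigma_t$, $t\in[0,1]$, be a family of $\K^q$-valued functions, possibly with further parameters, and let $\varphi_t$ be the flow of $X_{\sigma_t}$. There is a family of invertible matrices $B_t(x)$ such that
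\begin{equation}\label{eq:push}
d_x\varphi_t\big(X_{B_t(x)w}(x)\big)=X_w(\varphi_t(x)),\qquad w\in\K^q.
\end{equation}
If $\sigma_t=v$ is constant, then $B_tv=v$, and $B_t=\id$ for $v=0$.
\end{lemma}

\begin{proof}
We have $[X_{\sigma_t},X_w]=X_{b_tw}$, where $b_tw=c(\sigma_t,w)-X_w(\sigma_t)$. For fixed $x$, the linear map $M_t\colon w\mapsto(\varphi_t^*X_w)(x)$ therefore satisfies $\dot M_t=M_t\,b_t(\varphi_t(x))$. Let $B_t$ be the solution of $\dot B_t=B_t\,b_t(\varphi_t(x))$ with $B_0=\id$. Then $M_t=M_0B_t$, which is \eqref{eq:push}. If $\sigma_t=v$, then $b_t=c(v,\cdot)$ kills $v$, and it vanishes for $v=0$.
\end{proof}

Thus $\varphi_t$ maps $X_\sigma$ to $X_{\sigma'}$, with $\sigma'(\varphi_t(x))=B_t(x)^{-1}\sigma(x)$. In particular, it preserves the condition $\sigma(0)=0$.

Take $\sigma_t=v$, so that $\exp_x(v)=\varphi_1(x)$. The derivative of $\exp_x$ at $v$ in the direction $w$ is $d_x\varphi_1\int_0^1(\varphi_t^*X_w)(x)\,dt$. By \eqref{eq:push},
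\begin{equation}\label{eq:J}
d_v\exp_x(w)=X_{J(v,x)w}\big(\exp_x(v)\big),\qquad J(v,x)=B_1(x)^{-1}\int_0^1B_t(x)\,dt.
\end{equation}
We have $J(0,x)=\id$ and $J(v,x)v=v$. From now on, $v$ and $x$ are small enough for $J(v,x)$ to be invertible.

\begin{lemma}\label{lem:path}
Let $y(t)$ be a curve with $\dot y=X_{a(t)}(y)$ and $y(0)=\exp_x(v_0)$, where $x$, $v_0$ and $a(t)$ are small. Then $y(t)=\exp_x(v(t))$ for $t\in[0,1]$, where
\[
\dot v=J(v,x)^{-1}a(t),\qquad v(0)=v_0.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:J}, both curves solve $\dot y=X_{a(t)}(y)$, and they have the same initial value.
\end{proof}

The solution $v$ depends smoothly on all parameters, holomorphically on holomorphic ones, and it vanishes when $v_0$ and $a$ do.

\subsection{Composition of logarithms}

\begin{lemma}\label{lem:mu}
There are $\K^q$-valued maps $\mu(w,v,x)$ and $\nu(w,v,x)$, defined near the origin and smooth or holomorphic, such that
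\[
\exp_{\exp_x(v)}(w)=\exp_x\big(\mu(w,v,x)\big),\qquad
\exp_{\exp_x(v)}\big(\nu(w,v,x)\big)=\exp_x(w).
\]
They satisfy $\mu(0,v,x)=\mu(v,0,x)=v$ and $\nu(v,v,x)=0$, and
\begin{equation}\label{eq:quad}
\mu(w,v,x)=w+v+O(|v|^2+|w|^2),\qquad \nu(w,v,x)=w-v+O(|v|^2+|w|^2).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu(w,v,x)$ be the value at $t=1$ of the solution in Lemma \ref{lem:path}, with $a(t)=w$ and $v_0=v$. Clearly $\mu(0,v,x)=v$. For $v=0$, the solution is $tw$, since $J(tw,x)w=w$. This gives the first expansion. By the implicit function theorem, the equation $\mu(\nu,v,x)=w$ defines $\nu$, and the remaining properties follow.
\end{proof}

A point may have many logarithms at $x$. The next lemma controls this ambiguity. It is a form of the lower bound for periods of closed orbits \cite{Yorke}, which Debord used to study holonomy groupoids \cite{Debord}.

\begin{lemma}\label{lem:kernel}
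For small $v$ and $x$, one has $\exp_x(v)=x$ if and only if $v$ belongs to the vector space
\[
N_x=\{v\in\K^q:X_v(x)=0\}.
\]
\end{lemma}

\begin{proof}
If $\varphi_t$ is the flow of $X_v$, then
\[
\exp_x(v)-x=\int_0^1X_v(\varphi_t(x))\,dt=\Big(\int_0^1d_x\varphi_t\,dt\Big)X_v(x).
\]
For small $v$, the matrix in parentheses is close to the identity.
\end{proof}

The dimension of $N_x$ varies with $x$, and we will never need to project onto it.

\begin{definition}\label{def:mod}
An \defn{action of $K$ modulo $\m\F$} is an open cover $(O_i)$ of $K$, together with families $\Phi_i(g,\cdot)$, $g\in O_i$, of local diffeomorphisms fixing the origin, subject to two conditions.
\begin{enumerate}
\item Near each point of $O_i$, there is a family of matrices $S(g,\cdot)$ such that $\Phi_i(g,\cdot)_*X_w=X_{S(g,\cdot)w}$ for all $w\in\K^q$.
\item Near each pair $(g,h)\in O_i\times O_j$ with $gh\in O_l$, there is a family $\theta(g,h,\cdot)$ with $\theta(g,h,0)=0$ and
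\[
\Phi_l(gh,x)=\exp_{\Phi_i(g,\Phi_j(h,x))}\big(\theta(g,h,x)\big).
\]
\end{enumerate}
\end{definition}

No compatibility is required between the various functions $\theta$.

\section{Averaging logarithms}\label{sec:avg}

In this section, we prove Theorem \ref{thm:lift}. We first reduce to a finite cover of $K$ and make the defect small by a dilation. We then describe one averaging step and estimate it, and finally we iterate. All derivatives in the estimates are real derivatives, so the two categories are treated together.

\subsection{Preparation}\label{sec:prep}

Choose compact subsets of finitely many $O_i$ whose interiors cover $K$. The pairs $(g,h)$ such that $g$, $h$ and $gh$ lie in three given ones form a compact set, which is covered by open sets carrying a function $\theta$. By the Lebesgue number lemma, we can therefore cover $K$ by finitely many small coordinate balls with the following properties. Each ball is assigned an index $i$, and $\Phi_i$ and $S$ are defined near its closure. For any three balls, one function $\theta$ is defined near the closure of the set of pairs $(g,h)$ with $g$, $h$ and $gh$ in these balls.

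Let $\Omega$ be the disjoint union of the balls, and let $\omega\mapsto\bar\omega$ be the map $\Omega\to K$. We call $\omega$ a \defn{lift} of $\bar\omega$, and we set
\[
\Omega_2=\{(\omega_1,\omega_2,\omega_3)\in\Omega^3:\bar\omega_1\bar\omega_2=\bar\omega_3\},
\]
with local coordinates $(\omega_1,\omega_2)$. We obtain families $\Phi^0_\omega$ on $\Omega$ and $\theta^0$ on $\Omega_2$, all of whose derivatives are bounded for $x$ in a fixed neighbourhood of the origin. They satisfy the \defn{defect equation}
\begin{equation}\label{eq:defect}
\Phi_{\omega_3}(x)=\exp_{\Phi_{\omega_1}(\Phi_{\omega_2}(x))}\big(\theta_{\omega_1\omega_2\omega_3}(x)\big).
\end{equation}
Since $\theta^0$ and the $X_i$ vanish at the origin, \eqref{eq:defect} shows that $d_0\Phi^0_\omega=\ell(\bar\omega)$ for a smooth linear representation $\ell$ of $K$. We use an $\ell$-invariant Euclidean norm on $\K^n$, and we write $B_r$ for its open balls.

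By Definition \ref{def:mod}(1), we can apply Lemma \ref{lem:path} to the curve $t\mapsto\Phi^0_\omega(\exp_x(tw))$. This gives a map $T^0$ with
\[
\Phi^0_\omega\big(\exp_x(w)\big)=\exp_{\Phi^0_\omega(x)}\big(T^0_\omega(w,x)\big),\qquad T^0_\omega(0,x)=0.
\]

Now conjugate everything by the dilation $x\mapsto\varrho x$, where $\varrho>0$ is small. The maps $\mu,\nu,T^0,\theta^0$ are replaced by their values at $\varrho x$, and the maps $\exp$ and $\Phi^0$, which fix the origin, by $\varrho^{-1}$ times their values at $\varrho x$. All of them are then defined for $x\in B_5$ and for $v,w$ in a ball independent of $\varrho$, and each of their derivatives is bounded independently of $\varrho$. Moreover, $\theta^0$ and $\Phi^0_\omega-\ell(\bar\omega)$ tend to zero with all derivatives as $\varrho\to0$.

Choose a compactly supported smooth function $\chi\ge0$ on $\Omega$ whose sum over the lifts of each $g\in K$ is $1$. Suppose that $f$ depends on $k\in K$ and on lifts $\xi_1,\dots,\xi_m$ of prescribed translates of $k$. Its \defn{average} is
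\[
\langle f\rangle=\int_K\ \sum_{\xi_1,\dots,\xi_m}\chi(\xi_1)\cdots\chi(\xi_m)\,f\;dk,
\]
where $dk$ is the Haar probability measure. A lift on which $f$ does not depend can be added or omitted. Since $\chi$ has compact support, the average depends smoothly on the translations.

We write $|f|_k$ for the supremum of the derivatives of $f$ of order at most $k$ in the variable $x$. The letters $C$ and $C_k$, and the implicit constants in $O(\cdot)$, denote bounds which depend only on the data above, and on $k$ for $C_k$. They do not depend on $\varrho$ or on the step of the iteration. The constant $c_0>0$ is chosen sufficiently small in terms of $C$.

Let $v_\omega(x)$ be smooth on $\Omega\times B_4$, with $v_\omega(0)=0$ and $|v|_2\le c_0$. We associate to it
\begin{equation}\label{eq:Phi}
\Phi_\omega(x)=\exp_{\Phi^0_\omega(x)}\big(v_\omega(x)\big),\qquad
\psi=\avg{\ell(k)^{-1}\Phi_\xi},\qquad
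D(s)=\{x\in B_3:|\psi(x)|<s\},
\end{equation}
where $\xi$ lifts $k$. The map $\psi$ is Bochner's average \cite{Bochner}, and $d_0\psi=\id$. For small $c_0$ and $\varrho$, the differentials of $\Phi_\omega$ and $\psi$ are within $1/10$ of $\ell(\bar\omega)$ and $\id$ on $B_4$. These maps are therefore bi-Lipschitz embeddings of $B_4$ whose images contain $B_3$, and $B_{1/2}\subset D(1)\subset D(2)\subset B_{9/4}$.

\begin{definition}
A \defn{stage} is a triple $(v,r,\theta)$, where $v$ is as above, $r\in[1,2]$, and $\theta$ is a smooth function on $\Omega_2\times D(r)$ which vanishes at $x=0$ and satisfies \eqref{eq:defect}. If $\K=\C$, we require $v$ and $\theta$ to be holomorphic on $D(r)$.
\end{definition}

Thus $(0,2,\theta^0)$ is a stage. The following lemma shows that the domains $D(s)$ are almost invariant, and that $\Phi_\omega$ transports logarithms.

\begin{lemma}\label{lem:stage}
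Let $(v,r,\theta)$ be a stage, and let $\varepsilon=|\theta|_0\le c_0$.
\begin{enumerate}
\item On $D(r)$, one has $\psi\circ\Phi_\omega=\ell(\bar\omega)\psi+O(\varepsilon)$. For $s\le r$, both $\Phi_\omega$ and $\Phi_\omega^{-1}$ map $D(s)$ into $D(s+C\varepsilon)$.
\item For $z\in B_3$ and small $w$, one has $\Phi_\omega(\exp_z(w))=\exp_{\Phi_\omega(z)}(T_\omega(w,z))$, where
\begin{equation}\label{eq:T}
T_\omega(w,z)=\nu\Big(\mu\big(v_\omega(\exp_z(w)),\,T^0_\omega(w,z),\,y\big),\ v_\omega(z),\ y\Big),\qquad y=\Phi^0_\omega(z).
\end{equation}
Moreover, $T_\omega(w,z)=L_\omega(z)w+O(|w|^2)$ for a linear map $L_\omega(z)$ of norm at most $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\xi$ lift $k$ and let $\xi'$ lift $k\bar\omega$. By \eqref{eq:defect}, $\Phi_\xi\circ\Phi_\omega=\Phi_{\xi'}+O(\varepsilon)$ on $D(r)$. The invariance of $dk$ then gives
\[
\psi\circ\Phi_\omega=\avg{\ell(k)^{-1}\Phi_{\xi'}}+O(\varepsilon)=\ell(\bar\omega)\psi+O(\varepsilon).
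\]
This proves the assertion for $\Phi_\omega$. For $x\in D(s)$, the point $x_1=\psi^{-1}(\ell(\bar\omega)^{-1}\psi(x))$ lies in $D(s)$ and satisfies $\Phi_\omega(x_1)=x+O(\varepsilon)$. Hence $\Phi_\omega^{-1}(x)=x_1+O(\varepsilon)$.

(2) By the definitions of $T^0$ and $\mu$, the first argument of $\nu$ in \eqref{eq:T} is a logarithm of $\Phi_\omega(\exp_z(w))$ at $y$. The second is a logarithm of $\Phi_\omega(z)$ at $y$, which proves the identity. We have $T_\omega(0,z)=0$ by Lemma \ref{lem:mu}. The first two derivatives of $T_\omega$ in $w$ are bounded because $|v|_2\le c_0$.
\end{proof}

\subsection{One step}\label{sec:step}

Fix a stage $(v,r,\theta)$ and a number $\delta\in(0,1/10]$, and assume that
\begin{equation}\label{eq:small}
\varepsilon=|\theta|_0\le c_0\delta,\qquad |\theta|_1\le1.
\end{equation}
For $(\omega,\xi,\xi')\in\Omega_2$, set $\eta_{\omega\xi\xi'}=\theta_{\omega\xi\xi'}\circ\Phi_\xi^{-1}$. By Lemma \ref{lem:stage}(1), this function is defined on $D(r-\delta)$, and \eqref{eq:defect} becomes
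\begin{equation}\label{eq:eta}
\Phi_{\xi'}\big(\Phi_\xi^{-1}(x)\big)=\exp_{\Phi_\omega(x)}\big(\eta_{\omega\xi\xi'}(x)\big).
\end{equation}
We have $|\eta|_0\le\varepsilon$ and $|\eta|_1\le C|\theta|_1$. The same bounds hold for
\[
u_\omega=\avg{\eta_{\omega\xi\xi'}},
\]
where $\xi$ lifts $k$ and $\xi'$ lifts $\bar\omega k$.

Choose a smooth function $\beta$ with values in $[0,1]$ and compact support in $D(r-\delta)$, which equals $1$ on $D(r-2\delta)$ and satisfies $|\beta|_k\le C_k\delta^{-k}$. We define, on $\Omega\times B_4$,
\begin{equation}\label{eq:vnew}
v'_\omega(x)=\mu\big(\beta(x)u_\omega(x),\,v_\omega(x),\,\Phi^0_\omega(x)\big).
\end{equation}
Then $|v'-v|_0\le C\varepsilon$ and $v'_\omega(0)=0$. On $D(r-2\delta)$, the maps associated to $v'$ by \eqref{eq:Phi} are
\[
\Phi'_\omega(x)=\exp_{\Phi_\omega(x)}\big(u_\omega(x)\big).
\]
The main point is that their defect has a much smaller logarithm.

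\begin{proposition}\label{prop:step}
There is a smooth function $\theta'$ on $\Omega_2\times D(r-3\delta)$, vanishing at $x=0$, such that $\Phi'$ and $\theta'$ satisfy \eqref{eq:defect} and
\begin{equation}\label{eq:square}
|\theta'|_0\le C\,|\theta|_0\,|\theta|_1.
\end{equation}
If $\K=\C$, then $v'$ and $\theta'$ are holomorphic on $D(r-3\delta)$.
\end{proposition}

\begin{proof}
Fix $(\omega_1,\omega_2,\omega_3)\in\Omega_2$ and $x\in D(r-3\delta)$. We abbreviate $\omega_i$ to $i$ in subscripts, and we put
\[
z=\Phi_2(x),\qquad p=\Phi_1(z),\qquad \vartheta=\theta_{123}(x),
\]
so that $\Phi_3(x)=\exp_p(\vartheta)$. By Lemma \ref{lem:stage}(1) and \eqref{eq:small}, the points within distance $C\varepsilon$ of $z$ lie in $D(r-2\delta)$.

We first derive a substitute for the cocycle identity. Let $\xi$, $\xi'$ and $\xi''$ lift $k$, $\bar\omega_2k$ and $\bar\omega_3k$. We compute two logarithms at $p$ of the point $p''=\Phi_{\xi''}(\Phi_\xi^{-1}(x))$. By \eqref{eq:eta} for $(\omega_3,\xi,\xi'')$, one of them is
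\[
a=\mu\big(\eta_{3\xi\xi''}(x),\,\vartheta,\,p\big).
\]
For the other, let $z'=\Phi_{\xi'}(\Phi_\xi^{-1}(x))=\exp_z(\eta_{2\xi\xi'}(x))$. Then $p''=\Phi_{\xi''}(\Phi_{\xi'}^{-1}(z'))$. By \eqref{eq:eta} for $(\omega_1,\xi',\xi'')$ and Lemma \ref{lem:stage}(2), a second logarithm is
\[
b=\mu\big(\eta_{1\xi'\xi''}(z'),\,T_1(\eta_{2\xi\xi'}(x),z),\,p\big).
\]
Set $\alpha=\mu(-b,a,p)$. Since $\exp_p(a)=\exp_p(b)$, we have $\exp_p(\alpha)=p$, so $\alpha\in N_p$ by Lemma \ref{lem:kernel}. The point $p$ does not depend on $k$ or on the lifts, and $N_p$ is a vector space. Hence
\begin{equation}\label{eq:inN}
\langle\alpha\rangle\in N_p.
\end{equation}
Since $|z'-z|\le C\varepsilon$ and $\varepsilon\le|\theta|_1$, the expansions \eqref{eq:quad} give
\[
\alpha=\vartheta+\eta_{3\xi\xi''}(x)-\eta_{1\xi'\xi''}(z)-L_1(z)\,\eta_{2\xi\xi'}(x)+O(\varepsilon|\theta|_1).
\]
We average this identity, substituting $k'=\bar\omega_2k$ in the third term, and obtain
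\begin{equation}\label{eq:alpha}
\langle\alpha\rangle=\vartheta+u_3(x)-u_1(z)-L_1(z)\,u_2(x)+O(\varepsilon|\theta|_1).
\end{equation}

We now turn to the new maps. Let $z''=\Phi'_2(x)=\exp_z(u_2(x))$. The same two computations give $\Phi'_3(x)=\exp_p(a')$ and $\Phi'_1(\Phi'_2(x))=\exp_p(b')$, where
\[
a'=\mu\big(u_3(x),\,\vartheta,\,p\big),\qquad b'=\mu\big(u_1(z''),\,T_1(u_2(x),z),\,p\big).
\]
Expanding as before and comparing with \eqref{eq:alpha}, we find
\begin{equation}\label{eq:ab}
a'-b'=\langle\alpha\rangle+O(\varepsilon|\theta|_1).
\end{equation}
The vector $\langle\alpha\rangle$ is only known to be $O(\varepsilon)$. But $\exp_p(-\langle\alpha\rangle)=p$ by \eqref{eq:inN}, so $\mu(a',-\langle\alpha\rangle,p)$ is another logarithm of $\Phi'_3(x)$ at $p$. We can therefore set
\begin{equation}\label{eq:thetanew}
\theta'_{123}(x)=\nu\big(\mu(a',-\langle\alpha\rangle,p),\,b',\,p\big).
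\end{equation}
It satisfies \eqref{eq:defect} for $\Phi'$. By \eqref{eq:quad}, it equals $a'-\langle\alpha\rangle-b'+O(\varepsilon^2)$, so \eqref{eq:ab} gives \eqref{eq:square}.

At $x=0$, all the logarithms in these formulas vanish. For $x\in D(r-3\delta)$, the formulas only evaluate $v$ and $\theta$ at points of $D(r)$, and $\beta$ at points where it is locally equal to $1$. This gives the last assertion.
\end{proof}

\subsection{Higher derivatives}\label{sec:high}

The estimate \eqref{eq:square} uses one derivative of $\theta$. We compensate for this by showing that the step loses no derivatives in the high norms. Consider maps depending on parameters $\omega$ in $\Omega$ or $\Omega_2$ and on vector variables, which we denote collectively by $x$. For $k\ge1$ and $M,A\ge1$, we write $f\in\Bc_k(M,A)$ if $|f|\le A$ and
\begin{equation}\label{eq:class}
|D_\omega^iD_x^jf|\le A\,M^{2i+j-1}\qquad\text{for }1\le i+j\le k.
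\end{equation}
The exponent is zero for $(i,j)=(0,1)$, and it is positive in all other cases.

\begin{lemma}\label{lem:high}
In the setting of \S\ref{sec:step}, suppose that $v,\theta\in\Bc_k(M,1)$ with $M\ge\delta^{-1}$. Then $v',\theta'\in\Bc_k(M,C_k)$, where $C_k$ does not depend on $M$ or $\delta$.
\end{lemma}

\begin{proof}
By the chain rule, a derivative $D^i_\omega D^j_x$ of a composite $f(\omega,h(\omega,x))$ is a sum of terms
\[
D_\omega^{i_0}D_x^mf\cdot\prod_{l=1}^mD_\omega^{i_l}D_x^{j_l}h,\qquad \sum_{l=0}^mi_l=i,\quad\sum_{l=1}^mj_l=j,
\]
in which every factor is differentiated at least once. If $f$ and $h$ satisfy \eqref{eq:class}, the exponent of $M$ in such a term is
\[
(2i_0+m-1)+\sum_{l=1}^m(2i_l+j_l-1)=2i+j-1.
\]
So composition preserves \eqref{eq:class}, with a new constant $A$ which does not depend on $M$.

The fixed maps $\exp,\mu,\nu,\Phi^0,T^0$ belong to $\Bc_k(M,C_k)$, hence so do $\Phi$ and $T$. The same holds for $\Phi^{-1}$, by induction on the order. Indeed, when we differentiate $\Phi_\omega(\Phi_\omega^{-1}(x))=x$, the highest derivative of $\Phi^{-1}$ is multiplied by $D_x\Phi$, whose inverse is bounded, and the other terms have the form above. Averaging also preserves the class, since $\chi$ and the translations in $K$ have bounded derivatives.

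It remains to consider the product $\beta u$. In Leibniz's formula, a term in which $u$ is differentiated has the required bound because $\delta^{-1}\le M$. The remaining term satisfies $|D_x^j\beta|\,|u|\le C_k\delta^{-j}\varepsilon\le C_kM^{j-1}$ for $j\ge1$, by \eqref{eq:small}. The functions \eqref{eq:vnew} and \eqref{eq:thetanew} are obtained from $v$ and $\theta$ by a fixed number of these operations.
\end{proof}

We will use the interpolation inequality
\begin{equation}\label{eq:interp}
\|f\|_{C^i}\le C_k\,\|f\|_{C^0}^{1-i/k}\,\|f\|_{C^k}^{i/k},\qquad 0\le i\le k,
\end{equation}
on a fixed bounded convex open set \cite[Appendix A]{Hormander}. By rescaling, it holds on a ball of radius $\delta\le1$ with an additional factor $\delta^{-i}$.

\subsection{Convergence}

\begin{proof}[\textnormal{\bfseries Proof of Theorem \ref{thm:lift}}]
Let $t>0$ be small, and set
\[
t_j=t^{(3/2)^j},\qquad \delta_j=2^{-j}/10,\qquad r_0=2,\qquad r_{j+1}=r_j-5\delta_j.
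\]
Then $r_j>1$ for all $j$. Starting from $(0,2,\theta^0)$, we construct stages $(v^j,r_j,\theta^j)$ with
\begin{equation}\label{eq:ind}
|\theta^j|_0\le t_j,\qquad |\theta^j|_1\le t_j^{2/3}.
\end{equation}
We write $\psi_j$ and $D_j(s)$ for the associated objects \eqref{eq:Phi}. The number $t$ is fixed below independently of $\varrho$, and $\varrho$ is then chosen so that \eqref{eq:ind} holds for $j=0$.

Suppose that the stages up to the index $j$ have been constructed. For small $t$, \eqref{eq:ind} implies \eqref{eq:small} with $\delta=\delta_j$. Let $v^{j+1}$ and $\theta^{j+1}$ be the result of \S\ref{sec:step}.

We first bound the high norms. Fix $k$, and choose $M_0\ge10$, independent of $\varrho$, with $\theta^0\in\Bc_k(M_0,1)$. Let $C_k\ge2$ be as in Lemma \ref{lem:high}, and put $M_l=C_k^lM_0\ge\delta_l^{-1}$. Then $v^l,\theta^l\in\Bc_k(M_l,1)$ for $l\le j$, by induction on $l$. Indeed, the functions and their first derivatives in $x$ are bounded by $1$, by \eqref{eq:ind} and the definition of a stage. For the other derivatives, the exponent in \eqref{eq:class} is positive, so replacing $M$ by $C_kM$ absorbs the constant of Lemma \ref{lem:high}. A last application of the lemma gives a constant $A_k$, independent of $j$, $t$ and $\varrho$, such that
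\begin{equation}\label{eq:growth}
\text{all derivatives in }(\omega,x)\text{ of order at most }k\text{ of }v^j,\ v^{j+1}\text{ and }\theta^{j+1}\text{ are bounded by }A_k^{j+1}.
\end{equation}

We next close the induction, using \eqref{eq:growth} with $k=4$. The letter $A$ denotes constants independent of $j$, $t$ and $\varrho$. Since $|v^{j+1}-v^j|_0\le Ct_j$, interpolation on $B_4$ gives
\[
|v^{j+1}-v^j|_2\le A^{j+1}t_j^{1/2}.
\]
For small $t$, the sum of these bounds over all $j$ is at most $c_0$, so $|v^{j+1}|_2\le c_0$. We also have $|\psi_{j+1}-\psi_j|_0\le Ct_j$. It follows that the $\delta_j$-neighbourhood of $D_{j+1}(r_{j+1})$ is contained in $D_j(r_j-3\delta_j)$. On the latter set, \eqref{eq:square} gives
\[
|\theta^{j+1}|_0\le Ct_j^{5/3}\le t_{j+1}.
\]
Interpolating on balls of radius $\delta_j$, we obtain on $D_{j+1}(r_{j+1})$
\[
|\theta^{j+1}|_1\le A^{j+1}t_{j+1}^{3/4}\le t_{j+1}^{2/3}.
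\]
Since $t_j$ decreases doubly exponentially, one choice of $t$ makes all these inequalities hold for every $j$. So $(v^{j+1},r_{j+1},\theta^{j+1})$ is a stage satisfying \eqref{eq:ind}.

The iteration is now defined for all $j$, and \eqref{eq:growth} holds for all $k$ and $j$. Each component of $\Omega\times B_4$ is a product of balls, on which \eqref{eq:interp} gives
\[
\|v^{j+1}-v^j\|_{C^k}\le C_k\big(t_j\,A_{2k}^{j+1}\big)^{1/2}.
\]
The right-hand side is summable. Hence $v^j$ converges with all derivatives to a smooth function $v$ with $v_\omega(0)=0$, which is holomorphic on $B_{1/2}$ if $\K=\C$. Let $\Phi$ and $\psi$ be associated to $v$ by \eqref{eq:Phi}. Passing to the limit in Lemma \ref{lem:stage}(1) gives $\psi\circ\Phi_\omega=\ell(\bar\omega)\psi$ on $B_{1/2}$. Thus, near the origin, $\Phi_\omega=\rho_{\bar\omega}$ for the action
\[
\rho_g=\psi^{-1}\circ\ell(g)\circ\psi.
\]
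The formula in the theorem is the definition \eqref{eq:Phi} of $\Phi_\omega$, after undoing the dilation.
\end{proof}

\begin{remark}\label{rem:real}
The construction respects real structures. Suppose that $\K=\C$, that the $X_i$ are real, and that $K$ has an involutive automorphism $g\mapsto g^*$. Suppose also that the collection of families $\Phi_i$ is stable under replacing $\Phi(g,x)$ by $\overline{\Phi(g^*,\bar x)}$. Then we can arrange that $\rho_{g^*}(\bar x)=\overline{\rho_g(x)}$ and that $\psi$ is real.

To see this, take $c$ real, and take for $\Omega$ the disjoint union of a sufficiently fine collection of balls and of its image under the involution. The involution acts freely on the balls and on triples of balls. We can therefore choose $S$ and $\theta^0$ on one member of each orbit and define them on the other by conjugation. We also take $\chi$ invariant. Near the origin, where the cutoff functions equal $1$, all the formulas of \S\ref{sec:step} then commute with conjugation. So the germs of $v^j$ and $\theta^j$ are symmetric for every $j$. By analytic continuation, $v^j$ is symmetric on a fixed ball, and so is the limit.
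\end{remark}

\section{The Levi decomposition}\label{sec:levi}

In this section, we associate an action modulo $\m\F$ to a semisimple subalgebra $\s\subset\g$, and we deduce Theorems \ref{thm:levi} and \ref{thm:conn}. We begin with the smooth and holomorphic cases. Let $\kk=\s$ in the first case, and let $\kk$ be a compact real form of $\s$ in the second. The simply connected Lie group $K$ with Lie algebra $\kk$ is compact, by Weyl's theorem.

\subsection{Flows along paths in the group}

The classes of the $X_i$ span $\g$, so there is a linear map $\sigma\colon\s\to\K^q$ such that $Y(a)=X_{\sigma(a)}$ lifts $a\in\s$. Since $\s$ is a subalgebra of $\F/\m\F$, we can write
\begin{equation}\label{eq:curv}
[Y(a),Y(b)]-Y([a,b])=X_{R(a,b)},
\end{equation}
where $R$ is bilinear in $(a,b)$ and vanishes at $x=0$.

A \defn{path} is a smooth map $\gamma\colon[0,1]\to K$ which starts at the identity and is constant near both endpoints. Let $\Phi_\gamma$ be the time-one flow of the time-dependent vector field $-Y(\dot\gamma\gamma^{-1})$. The composite $\Phi_\gamma\circ\Phi_{\gamma'}$ is associated to the path which follows $\gamma'$ and then $\gamma(\cdot)\gamma'(1)$. This path ends at $\gamma(1)\gamma'(1)$.

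\begin{lemma}\label{lem:homotopy}
Let $\gamma_0$ and $\gamma_1$ be smooth families of paths with $\gamma_0(1)=\gamma_1(1)$. Near each value of the parameter, there is a family $\theta$ with $\theta(0)=0$ and $\Phi_{\gamma_1}(x)=\exp_{\Phi_{\gamma_0}(x)}(\theta(x))$.
\end{lemma}

\begin{proof}
Since $K$ is simply connected, locally in the parameter there is a smooth family of homotopies $\gamma_s$ with fixed endpoints. Set $a=(\partial_t\gamma)\gamma^{-1}$ and $b=(\partial_s\gamma)\gamma^{-1}$. Then $\partial_tb-\partial_sa=[a,b]$, and $b=0$ for $t=0$ and $t=1$. Let $\varphi_{s,t}$ be the flow in $t$ of $V=-Y(a)$, and define $W$ by $\partial_s\varphi_{s,t}=W\circ\varphi_{s,t}$. The equality of mixed derivatives reads $\partial_tW+[V,W]=\partial_sV$. By \eqref{eq:curv}, the vector field $W'=W+Y(b)$ therefore satisfies
\[
\partial_tW'+[V,W']=-X_{R(a,b)},\qquad W'|_{t=0}=0.
\]
It follows that
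\[
W|_{t=1}=W'|_{t=1}=-\int_0^1\big(\varphi_{s,1}\circ\varphi_{s,t}^{-1}\big)_*X_{R(a,b)}\,dt.
\]
By Lemma \ref{lem:flow}, the right-hand side is $X_{\tau_s}$ for a family $\tau_s$ with $\tau_s(0)=0$. For small $x$, we can thus apply Lemma \ref{lem:path} to the curve $s\mapsto\Phi_{\gamma_s}(x)$, with base point $\Phi_{\gamma_0}(x)$ and $v_0=0$. This gives $\theta$.
\end{proof}

Cover $K$ by open sets $O_i$ carrying smooth families of paths $\gamma_{i,g}$ which end at $g$, and set $\Phi_i(g,\cdot)=\Phi_{\gamma_{i,g}}$. By Lemmas \ref{lem:flow} and \ref{lem:homotopy}, this is an action of $K$ modulo $\m\F$. We arrange that the identity lies in only one member $O_0$ of the cover, and that $\gamma_{0,g}$ is a reparametrization of the one-parameter subgroup through $g$. For small $a\in\kk$, we then have
\begin{equation}\label{eq:near}
\Phi_0(e^a,x)=\exp_x(-\sigma(a)).
\end{equation}

\subsection{The normal form}

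\begin{proof}[\textnormal{\bfseries Proof of Theorem \ref{thm:levi}}]
Suppose first that $\F$ is smooth or holomorphic, and let $\rho$ be the action given by Theorem \ref{thm:lift}. The formula
\[
Z(a)=-\frac{d}{dt}\Big|_{t=0}\rho_{e^{ta}}
\]
defines a morphism from $\kk$ to the Lie algebra of vector fields. Its values are linear in the coordinates $\psi$.

We show that $Z(a)$ is a lift of $a$ to $\F$. By \eqref{eq:near} and Lemma \ref{lem:mu},
\[
\rho_{e^{ta}}(x)=\exp_x(w_t(x)),\qquad w_t(x)=\mu\big(v(e^{ta},x),\,-t\sigma(a),\,x\big).
\]
Since $\exp_x(w_0(x))=x$, formula \eqref{eq:J} gives $Z(a)=X_\zeta$ with $\zeta(x)=-J(w_0(x),x)\,\dot w_0(x)$. So $Z(a)\in\F$. At the origin, $w_t(0)=-t\sigma(a)$, so $\zeta(0)=\sigma(a)$ and $Z(a)-Y(a)\in\m\F$. In the holomorphic case, we extend $Z$ from $\kk$ to $\s$ by complex linearity.

It remains to extend $Z$ to $\g$. Choose an $\s$-invariant complement $\mathfrak n$ of $\s$ in $\g$, and a linear lift $Z_0\colon\mathfrak n\to\F$. Locally in $g\in K$, the maps $\rho_g$ are smooth families of composites of flows of the $Z(a)$. By Lemma \ref{lem:flow} and a partition of unity on $K$, they act on the generators of $\F$ by a family of matrices. The differential of this action of $K$ on $\F$ is $a\mapsto[Z(a),\cdot]$, so the induced action on $\g$ integrates the adjoint action of $\kk$. For $b\in\mathfrak n$, we set
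\[
Z(b)=\int_K(\rho_g)_*Z_0(g^{-1}\cdot b)\,dg.
\]
Integrating the coefficients shows that $Z(b)$ belongs to $\F$ and lifts $b$. The map $Z$ is $K$-equivariant, and differentiating gives $[Z(a),Z(b)]=Z([a,b])$ for $a\in\s$.

Now let $\F$ be real analytic. Its complexification is a holomorphic foliation with real generators and isotropy Lie algebra $\g\otimes\C$. If $\s=\mathfrak t\oplus\mathfrak p$ is a Cartan decomposition, then $\kk=\mathfrak t\oplus i\mathfrak p$ is a compact real form of $\s\otimes\C$ which is stable under conjugation. Conjugation integrates to an involution of $K$. We take $\sigma$ real and the collection of families of paths stable under this involution. By Remark \ref{rem:real}, the coordinates $\psi$ are real and $Z$ is real on $\s$. Replacing $Z$ on $\g$ by its real part gives the required section with values in $\F$.
\end{proof}

\begin{proof}[\textnormal{\bfseries Proof of Theorem \ref{thm:conn}}]
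Apply Theorem \ref{thm:levi} with $\s=\g$. By Nakayama's lemma, the vector fields $Z(a)$ generate $\F$. They are linear, so they coincide with their linear parts, which define the action of $\g$ on the tangent space.
\end{proof}

\begin{example}\label{ex:GS}
Guillemin and Sternberg constructed a smooth action of $\mathfrak{sl}_2(\R)$ on $\R^3$ whose linear part is the adjoint representation, and which has three-dimensional orbits arbitrarily close to the origin \cite{GS68} (see also \cite{CG}). The foliation which it generates has isotropy Lie algebra $\mathfrak{sl}_2(\R)$. It is not linearizable, since adjoint orbits have dimension at most two.
\end{example}

\begin{remark}
At a point where a singular foliation does not vanish, it splits locally as the product of its leaf and a transverse foliation which vanishes at the point and has the same isotropy Lie algebra \cite{Cerveau,AS}. Theorems \ref{thm:levi} and \ref{thm:conn} apply to the transverse foliation. We do not address the smooth or analytic versions of the results of \cite{LR,FL} along an entire leaf.
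\end{remark}

\section{Reductive groups acting on analytic singularities}\label{sec:red}

In this section, we prove Theorem \ref{thm:red} by applying Theorem \ref{thm:lift} to a foliation of vector fields preserving the ideal $I=(f_1,\dots,f_m)$. We use Artin's approximation theorem \cite{Artin}: if a system of holomorphic equations $E(z,y)=0$, defined near $(0,y_0)$, has a formal solution $y(z)$ with $y(0)=y_0$, then it has a convergent solution with the same value at $0$.

\subsection{Formal logarithms}

For $L\ge2$, let $\F_L$ be the module of vector fields which preserve $I$ and have coefficients in $\m^L$. It is finitely generated and closed under the bracket. We take $\F=\F_N$, with generators $X_1,\dots,X_q$. By the Artin--Rees lemma, we can fix $L\ge N$ with
\begin{equation}\label{eq:AR}
\F_L\subset\m\F.
\end{equation}

Let $p$ denote finitely many complex parameters, and let $R$ be $\C\{p,x\}$ or $\C[[p,x]]$. The ring $R$ is flat over $\Oc$, and $\F_L$ is the kernel of the $\Oc$-linear map $\m^L\Oc^n\to(\Oc/I)^m$, $X\mapsto(X(f_i))_i$. Hence $R\F_L$ consists of all the vector fields in the variables $x$ which have coefficients in $\m^LR$ and preserve $IR$. The same holds for $\F_N$.

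\begin{lemma}\label{lem:inner}
Let $\Psi(p,x)$ be a holomorphic family of germs of diffeomorphisms which preserves $I\,\C\{p,x\}$ and is congruent to the identity modulo $\m^L$. Then $\Psi(p,x)=\exp_x(\theta(p,x))$ for a holomorphic germ $\theta$ with $\theta(p,0)=0$.
\end{lemma}

\begin{proof}
Let $R=\C[[p,x]]$. The operator $\Psi^*-\id$ maps $\m^jR$ into $\m^{j+1}R$. As in \cite[\S2.2]{AM}, the series
\[
\log\Psi^*=\sum_{j\ge1}\frac{(-1)^{j+1}}{j}(\Psi^*-\id)^j
\]
therefore converges to a formal vector field in the variables $x$, whose time-one flow is $\Psi$. Its coefficients lie in $\m^LR$. It preserves $IR$, since each term does and ideals of $R$ are closed. By \eqref{eq:AR}, it equals $X_\tau$ for some $\tau\in\m R^q$.

Let $\varphi_t$ be its formal flow. Since $\tau\in\m R^q$, the equation $\dot v=J(v,x)^{-1}\tau(\varphi_t(x))$ with $v(0)=0$ can be solved order by order in $x$, with coefficients polynomial in $t$, and $v(t)\in\m R^q$. The proof of Lemma \ref{lem:path} gives $\Psi(p,x)=\exp_x(v(1))$. Thus the holomorphic equation
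\[
\Psi(p,x)=\exp_x\big(x_1y_1+\dots+x_ny_n\big)
\]
has a formal solution $y_1,\dots,y_n\in R^q$. Artin's theorem provides a convergent one.
\end{proof}

\subsection{Convergent actions}

\begin{proof}[\textnormal{\bfseries Proof of Theorem \ref{thm:red}}]
We first lift the given action to $\C[[x]]$. By complete reducibility, applied modulo successive powers of the maximal ideal, the cotangent space of the completion of $\Oc/I$ has a $G$-equivariant lift to its maximal ideal. Since $I\subset\m^2$, a basis of this lift comes from a system of formal coordinates on $\C^n$. Letting $G$ act linearly in these coordinates gives formal diffeomorphisms $\widehat\Phi_g$ which preserve $I\,\C[[x]]$ and satisfy $\widehat\Phi_{gh}=\widehat\Phi_g\circ\widehat\Phi_h$. The pullback by $\widehat\Phi_g$ induces the action of $g^{-1}$, and the coefficients of $\widehat\Phi_g$ are regular functions on $G$.

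Let $K\subset G$ be a maximal compact subgroup, and let $p$ be holomorphic coordinates on $G$ centred at a point of $K$. With $R=\C[[p,x]]$, the series $f_i(\widehat\Phi_p(x))$ lies in $IR+\m^jR$ for every $j$, hence in $IR$. Let $P(p,x)$ be the sum of the terms of $\widehat\Phi_p$ of degree less than $L$ in $x$. The holomorphic system
\[
f_i\Big(P(p,x)+\sum_{|\beta|=L}x^\beta y_\beta\Big)=\sum_ja_{ij}f_j(x),\qquad 1\le i\le m,
\]
in the unknowns $y_\beta$ and $a_{ij}$ then has a formal solution, and so a convergent one. We obtain a holomorphic family $\Phi(p,x)$, congruent to $\widehat\Phi_p$ modulo $\m^L$, whose pullback maps $I\,\C\{p,x\}$ into itself. An automorphism of a Noetherian ring which maps an ideal into itself maps it onto itself, so $\Phi$ preserves this ideal. The same is true at all nearby values of the parameter.

Such families, restricted to $K$, are defined on the members of an open cover of $K$. They form an action modulo $\m\F$. Indeed, $\Phi_*X_j$ preserves $I\,\C\{p,x\}$ and vanishes to order $N$ in $x$, so it lies in $\C\{p,x\}\F$. This is condition (1) of Definition \ref{def:mod}. For three of the families, the map
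\[
\Phi_l(gh,\cdot)\circ\big(\Phi_i(g,\cdot)\circ\Phi_j(h,\cdot)\big)^{-1}
\]
is congruent to the identity modulo $\m^L$, because $\widehat\Phi$ is an action. Lemma \ref{lem:inner} then gives condition (2).

Let $\rho$ be the action of $K$ given by Theorem \ref{thm:lift}. The $X_j$ preserve $I$, so solving a linear differential equation along their flows gives
\[
f_i(\exp_x(v))=\sum_jb_{ij}(v,x)f_j(x)
\]
with $b_{ij}$ holomorphic. They also vanish to order $N$, so $\exp_x(v)\equiv x$ modulo $\m^N$. The formula for $\rho_g$ in Theorem \ref{thm:lift} now shows that $\rho_g$ preserves $I$ and is congruent to $\widehat\Phi_g$ modulo $\m^N$.

In the coordinates $\psi$, the action $\rho$ is the linear part of $\widehat\Phi$, so it extends to a linear action of $G$. Since $K$ is Zariski dense in $G$, this extension preserves $I+\m^j$ for every $j$, and hence $I$. For the same reason, it induces the given action on $\Oc/(I+\m^N)$.
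\end{proof}

\end{document}
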